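\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath,parskip,hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\FO}{\mathbb{F}\mathrm{O}}
\newcommand{\Op}{\mathrm{O}^+}
\newcommand{\Pol}{\mathcal{O}}
\newcommand{\Hsp}{\mathcal{H}}
\newcommand{\Fm}{\mathcal{F}}
\newcommand{\Tt}{\mathcal{T}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ot}{\otimes}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Aut}{Aut}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lem}[Theorem]{Lemma}
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{Cor}[Theorem]{Corollary}

\title{The factor $L(\FO_N)$ has trivial fundamental group for every $N\geq 3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We show that the von Neumann algebra of the free orthogonal quantum group $\Op_N$ has strictly positive $1$-bounded entropy for every $N\geq 3$. As this entropy is known to be finite, the fundamental group is trivial. The same holds for the symplectic free orthogonal quantum groups of size at least $4$ and for the quantum permutation groups $S_{N^2}^+$, $N\geq3$. The proof rests on a stability theorem: an equivariant matrix which almost satisfies the relations of $\Op_N$ in operator norm is close to an exact solution, once free variables are adjoined. The correction is a free martingale, built from an explicit identity for Jones--Wenzl projections.
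\end{abstract}

AMS 2020 \emph{Mathematics subject classification}: 46L10, 46L54, 46L67.

\section*{Introduction}

The free orthogonal quantum group $\Op_N$ of Wang~\cite{Wan} is defined by a universal unitary $N\times N$ matrix $U=[u_{ij}]$ with self-adjoint entries. For $N\geq3$ its von Neumann algebra $L(\FO_N)$ resembles a free group factor in many ways. It is a full solid II$_1$ factor~\cite{VV} with the Haagerup property~\cite{Bra1} and without Cartan subalgebra~\cite{Iso}. It has the completely contractive approximation property, a result of Freslon~\cite{Fre} which De Commer, Freslon and Yamashita~\cite{DFY} extended to all free orthogonal, free unitary and quantum automorphism groups. Nevertheless, Brannan and Vergnioux~\cite{BV} proved that it is not a free group factor, by showing that it is strongly $1$-bounded in the sense of Jung~\cite{Jun}.

Strong $1$-boundedness of a factor $M$ means that its \emph{$1$-bounded entropy} $h(M)$, introduced by Hayes~\cite{Hay}, is finite. This invariant counts the matrix approximations of $M$ up to unitary conjugacy. Our main result, Theorem~\ref{Thm:main}, is that
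\[
0<h(L(\FO_N))<\infty\qquad\text{for every }N\geq 3 .
\]
Hayes, Jekel and Kunnawalkam Elayavalli~\cite{HJK} proved that $h(M^t)=t^{-2}h(M)$, and pointed out that they knew no algebra of finite nonzero entropy. Their formula now shows that the amplifications of $L(\FO_N)$ are mutually nonisomorphic. This is the opposite of what happens for free group factors, whose fundamental group is $\R_+^*$ by the isomorphism announced in~\cite{OAI}. We do not use that result. The first factors with trivial fundamental group, due to Popa~\cite{Pop}, relied on relative property~(T), which the Haagerup property rules out here.

To bound the entropy from below we must deform $U$ in a nontrivial way. This cannot be done to first order in the coarse bimodule, because the first $L^2$-Betti number of $\FO_N$ vanishes~\cite{Ver}. We therefore leave the set of exact solutions, and return to it by using second order terms, in the spirit of Nash's construction of isometric embeddings~\cite{Nas}. Let $X$ be an equivariant matrix with self-adjoint entries whose error $R=XX^*-1$ has norm at most $r$. We find a matrix $\xi$ with self-adjoint entries, linear in new free circular variables, with the following properties.
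\begin{enumerate}
\item The norm of $\xi$ is of order $1$.
\item The first order term $\xi X^*+X\xi^*$ is of order $r$.
\item The conditional expectation of $\xi\xi^*$ is a scalar matrix minus $2\lambda R$, up to an error of order $r$, where $\lambda=r^{-1/10}$.
\end{enumerate}
A free martingale with such increments halves the error in time $1/\lambda$. These times are summable as $r$ runs through the powers of $1/2$, and so are their square roots. The process therefore converges to an exact solution (Theorem~\ref{Thm:stability}). Equivariance forces this solution to have the Haar distribution.

Conditions 1 and 2 come from a cocycle with values in a weakly regular representation. Such a cocycle was found by Fima and Vergnioux~\cite{FV}, and it corresponds to the derivative at the counit of the central states of~\cite{Bra1,DFY}. The main point is condition 3. For this we perturb the cocycle by an explicit series which depends linearly on $R$. The calculation belongs to the annular Temperley--Lieb theory of~\cite{Jon,GJ}, but we carry it out directly. It is exact, so no asymptotics in $N$ are involved. The passage from deformations to entropy uses Gaussian concentration, following an idea of Hayes, Jekel, Nelson and Sinclair~\cite{HJNS}.

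The last section transfers the result to other quantum groups. Our constants depend on $N$, so the argument neither computes $h(L(\FO_N))$ nor compares different values of $N$.

\section{Preliminaries}\label{sec:prelim}

We fix $N\geq3$. The letter $C$ denotes positive constants which depend only on $N$, and $O(\cdot)$ and $\asymp$ refer to such constants. The number $r_0>0$ also depends only on $N$, and will be decreased finitely many times. Inner products are linear in the second variable.

\subsection{Free orthogonal quantum groups}

Let $\Pol$ be the Hopf $*$-algebra of $\Op_N$, let $\varphi$ be its Haar trace, and put $M=L(\FO_N)$. Put $H=\C^N$ and $t=\sum_i e_i\ot e_i$. We write $\cap_j\colon H^{\ot n}\to H^{\ot n-2}$ for the application of $t^*$ to the legs $j,j+1$. By Banica's work~\cite{Ban}, the intertwiners between tensor powers of $U$ have the Temperley--Lieb diagrams as a basis. In particular, $(\id\ot\varphi)(U^{\ot n})$ is the projection onto the span of the noncrossing pairings, and $\chi=\sum_i u_{ii}$ is semicircular of norm $2$.

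The irreducible representations $U^{(n)}$ act on $H_n=\bigcap_j\ker\cap_j\subset H^{\ot n}$. We always use real orthonormal bases of these spaces. If $q+q^{-1}=N$ with $0<q<1$, then
\[
d_n=\dim H_n=\frac{q^{-n-1}-q^{n+1}}{q^{-1}-q}\asymp q^{-n},\qquad \frac{d_n}{d_{n+1}}\leq q<\frac25 ,
\]
and we put $d_{-1}=0$. The Jones--Wenzl projection $P_n$ onto $H_n$ is real and commutes with the reversal of the legs. It satisfies
\begin{align}
P_{n+1}&=P_n\ot1-\frac{d_{n-1}}{d_n}(P_n\ot1)\cap_n^*\cap_n(P_n\ot1),\label{eq:wenzl}\\
\cap_n(P_n\ot1)&=P_{n-1}\sum_{j=1}^n(-1)^{n-j}\frac{d_{j-1}}{d_{n-1}}\cap_j ,\label{eq:clasp}
\end{align}
and the mirror images of these identities. The first is Wenzl's recursion~\cite{Wen}, and the second follows from it by induction. The partial trace of $P_{n+1}$ over an outer leg is $(d_{n+1}/d_n)P_n$. The map
\[
\iota_n=(d_{n-1}/d_n)^{1/2}(1\ot P_n)(t\ot1)\colon H_{n-1}\to H\ot H_n
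\]
is an isometric intertwiner onto the complement of $H_{n+1}$. We put $\iota_0=0$.

\subsection{Equivariant matrices}

For a matrix $X$ over a $*$-algebra, $X^t$ is its transpose and $\overline X=[X_{ij}^*]$. We call $X$ \emph{real} if $\overline X=X$, or equivalently $X^t=X^*$. We write $\Tr X=\sum_iX_{ii}$, and $X\ot V$ for the matrix with entries $X_{ij}V_{\mu\nu}$.

Let $(A,\tau)$ be a tracial von Neumann algebra with a trace-preserving action $\beta\colon A\to A\bar\ot M$, and let $B$ be the fixed point algebra. The normalized trace of $M_N(A)$ is again denoted by $\tau$. A matrix $V$ over $A$ is \emph{equivariant} for a representation $w$ if $\beta(V_{\mu\nu})=\sum_\gamma V_{\mu\gamma}\ot w_{\gamma\nu}$. For $N\times N$ matrices we mean $w=U$. If $X,Y\in M_N(A)$ are equivariant, then so is $\overline X$, and $XY^*\in M_N(B)$. If $V,V'$ are equivariant for $U^{(n)},U^{(n')}$, the Schur orthogonality relations give
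\begin{equation}\label{eq:schur}
\tau(V_{\mu\gamma}^*\,y\,V'_{\mu'\gamma'})=\delta_{nn'}\delta_{\gamma\gamma'}\,d_n^{-1}\,\tau\bigl(y\,(V'V^*)_{\mu'\mu}\bigr)\qquad(y\in B).
\end{equation}
The entries of a real equivariant unitary in $M_N(A)$ have the same joint distribution as the $u_{ij}$, since they define an invariant state on $\Pol$.

\subsection{Adjoining circular variables}

If $L$ is a tracial von Neumann algebra, $\beta$ extends to a trace-preserving action on $A*L$ which fixes $L$. Indeed, $\beta(A)$ and $L\ot1$ are free in $(A*L)\bar\ot M$, because $(\tau\ot\id)\beta=\tau(\cdot)1$.

Let $A'=A*L$, where $L$ is generated by a finite free circular family. Let $B'$ be its fixed point algebra and $E\colon A'\to A$ the conditional expectation. A matrix is \emph{linear over $A$} if its entries are finite sums of terms $asb$ and $as^*b$, with $a,b\in A$ and $s$ in the family. In the Fock space picture~\cite{Shl}, a linear $D\in M_N(A')$ acts on $L^2(M_N(A'))$ as $\ell(D)+\ell(D^*)^*$. The creation operator $\ell(D)$ has range orthogonal to $L^2(M_N(A))$, and $\ell(D)^*y\ell(D)=E(D^*yD)$ for $y\in M_N(A)$.

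For a linear $D\in M_N(B')$, let $\tn D$ be the least $\rho\in[0,\infty]$ such that
\[
E(D^*yD)\leq\rho^2\tau(y)1\qquad\text{for all positive }y\in M_N(B).
\]
Since $E(D^*yD)\in M_N(B)$, this is the supremum of $\|yDx\|_2$ over $x,y\in M_N(B)$ with $\|x\|_2,\|y\|_2\leq1$. It therefore satisfies the triangle inequality, and
\[
\tn{D^*}=\tn D,\qquad \|D\|\leq2\tn D,\qquad \tn{yDx}\leq\|y\|\,\tn D\,\|x\|\quad(x,y\in M_N(B)).
\]

\subsection{The \texorpdfstring{$1$}{1}-bounded entropy}\label{sec:entropy}

For a neighbourhood $\mathcal U$ of the joint distribution of the $u_{ij}$, let $\Gamma_n(\mathcal U)$ be the set of real matrices over $M_n(\C)$ whose entries have norm at most $2$ and distribution in $\mathcal U$. Let $K_\eps(\Gamma_n(\mathcal U))$ be the least number of orbits, under entrywise conjugation by $\mathrm U(n)$, whose $\eps$-neighbourhoods for $\|\cdot\|_2$ cover this set. Then
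\[
h(M)=\sup_{\eps>0}\ \inf_{\mathcal U}\ \limsup_n\ n^{-2}\log K_\eps(\Gamma_n(\mathcal U))
\]
depends only on the tracial von Neumann algebra $M$~\cite{Hay}. We use the following facts.
\begin{enumerate}
\item[(a)] $M$ is a II$_1$ factor~\cite{VV}, and $h(M)<\infty$ by~\cite{BV} and \cite[Proposition~A.16]{Hay}.
\item[(b)] $M$ is Connes embeddable. For $N\geq4$ this is in~\cite{BCV}. For every $N$, the index two subfactor $L^\infty(\Aut^+(M_N))$ is embeddable by \cite[Theorem~B]{BEHY}, and the basic construction embeds $M$ in the $2\times2$ matrices over it.
\item[(c)] Every II$_1$ factor $P$ satisfies $h(P^t)=t^{-2}h(P)$ for all $t>0$ \cite[Proposition~1.3]{HJK}.
\end{enumerate}

\section{Approximate solutions}

In this section $X\in M_N(A)$ is real, and $R=XX^*-1$ satisfies $\|R\|\leq r\leq r_0$. Since $M_N(A)$ is finite, we also have $\|X^*X-1\|\leq r$. We first construct substitutes for the higher representations. It is essential that the error does not grow with $n$.

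\begin{Lem}\label{Lem:radial}
There are unitaries $V_n\in B(H_n)\ot A$ with $V_0=1$ such that, with $W_n=V_{n+1}\oplus\iota_nV_{n-1}\iota_n^*$,
\[
\|X\ot V_n-W_n\|\leq Cr\qquad(n\geq0).
\]
If $X$ is equivariant, then $V_n$ is equivariant for $U^{(n)}$.
\end{Lem}

\begin{proof}
Given $V_0,\dots,V_n$, put
\[
Y=P_{n+1}(X\ot V_n)P_{n+1},\qquad \eps_n=\|(X\ot V_n)\iota_n-\iota_nV_{n-1}\|,
\]
so that $\eps_0=0$. We have $\|P_{n+1}(X\ot V_n)\iota_n\|\leq \eps_n$, hence $\|YY^*-P_{n+1}\|\leq r+\eps_n^2$. As long as this is less than $1$, the polar part $V_{n+1}$ of $Y$ is unitary, and $\|Y-V_{n+1}\|\leq r+\eps_n^2$. It is equivariant if $X$ and $V_n$ are.

Replace the right hand factor $P_{n+1}$ of $Y$ by $1-\iota_n\iota_n^*$. With $\sigma_n=(d_{n-1}/d_n)^{1/2}\leq q^{1/2}$, we get
\begin{multline*}
(X\ot Y)\iota_{n+1}=\sigma_{n+1}(1\ot P_{n+1})(X\ot X\ot V_n)(t\ot1)\\
-\sigma_{n+1}\bigl(X\ot P_{n+1}(X\ot V_n)\iota_n\bigr)(1\ot\iota_n^*)(t\ot1).
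\end{multline*}
As $X$ is real, $(X\ot X)t=t+\sum e_i\ot e_k\ot R_{ik}$. So the first term is within $\sqrt N\,r$ of $\iota_{n+1}V_n$. The map $(1\ot\iota_n^*)(t\ot1)$ is $\sigma_n$ times the inclusion of $H_n$ in $H\ot H_{n-1}$. So the second term has norm at most $q\|X\|\eps_n$. It follows that
\[
\eps_{n+1}\leq Cr+\tfrac12\eps_n+2\eps_n^2 .
\]
For small $r_0$ this gives $\eps_n\leq Cr$ for all $n$.

We have now estimated three blocks of $X\ot V_n-W_n$. The fourth block is $\iota_n^*(X\ot V_n)P_{n+1}$. It is $O(r)$ because $(X\ot V_n)^*\iota_nV_{n-1}=\iota_n+O(r)$.
\end{proof}

The next lemma is an approximate form of Fell absorption. The exact solution it produces does not lie in a finite von Neumann algebra containing $A$, but it will let us reduce norm estimates to algebraic identities.

\begin{Lem}\label{Lem:fell}
Suppose that $X$ is equivariant. There are a faithful representation $A\subset B(\mathcal K)$ and a real unitary $X^\circ\in M_N(B(\mathcal K))$ with $\|X-X^\circ\|\leq Cr$.
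\end{Lem}

\begin{proof}
Represent $A$ on $\mathcal K=L^2(A)\ot L^2(M)$ through $\beta$. Apply Lemma~\ref{Lem:radial} to the real matrix $X^t$, obtaining $V'_n$ and $W'_n$. The formula
\[
\mathbf V(k\ot u^{(n)}_{\mu\nu})=\sum_\gamma (V'_n)_{\gamma\mu}k\ot u^{(n)}_{\gamma\nu}
\]
defines a unitary on $\mathcal K$. The operator $\beta(X_{ij})\mathbf V-\mathbf V(1\ot u_{ij})$ sends $k\ot u^{(n)}_{\mu\nu}$ to
\[
\sum_m(1\ot u_{mj})\sum_\gamma(X^t\ot V_n'-W'_n)_{m\gamma,i\mu}\,k\ot u^{(n)}_{\gamma\nu},
\]
so its norm is at most $Cr$. Put $X^\circ_{ij}=\mathbf V(1\ot u_{ij})\mathbf V^*$.
\end{proof}

\section{Cocycles with prescribed covariance}

\subsection{A recursion}

Let $K$ be a left $\Pol$-module. We identify $M_N(K)$ with $H^{\ot2}\ot K$. For $S\in H^{\ot n}\ot K$, define $\Lambda S\in H^{\ot n+2}\ot K$ by $(\Lambda S)_{i\mathbf mj}=u_{ij}S_{\mathbf m}$. Then
\begin{equation}\label{eq:lambda}
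\cap_{j+1}\Lambda S=\Lambda\cap_jS,\qquad \cap_1\Lambda^2S=S\ot t,\qquad \cap_{n+3}\Lambda^2S=t\ot S .
\end{equation}
On $M_N(K)$, the maps $\theta=\cap_1\Lambda$ and $\theta^{-1}=\cap_3\Lambda$ are inverse to each other. Explicitly,
\[
\theta Z=(U^*Z)^t,\qquad \theta^{-1}Z=UZ^t .
\]
Thus $\theta$ is a version of the edge reversing operator of~\cite{Ver,BV}. For $z\in K$, it exchanges $z1=[\delta_{ij}z]$ and $Uz=[u_{ij}z]$.

For $Z\in M_N(K)$ and $k\geq1$, define elements of $H^{\ot2k}\ot K$ by
\begin{align*}
T_k(Z)&=\Lambda^{k-1}Z,& y_k(Z)&=P_{2k}T_k(Z),\\
A_k(Z)&=(P_{2k-1}\ot1)T_k(Z),& B_k(Z)&=(P_{2k-1}\ot1)(y_{k-1}(Z)\ot t),
\end{align*}
with the convention $y_0=0$. For $R\in M_N(K)$ put
\[
b_k=\frac{d_k+d_{k-2}}{d_{2k-1}}=\frac N{q^k+q^{-k}},\quad
G_k=\frac{d_kR+d_{k-2}\theta^{-1}R}{d_{2k-1}},\quad
G'_k=\frac{d_{k-2}R+d_k\theta^{-1}R}{d_{2k-1}},
\]
and define $\Psi_k(R)\in H\ot H_{2k}\ot H\ot K$ by
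\begin{multline}\label{eq:Psi}
\Psi_k(R)=(-1)^{k+1}B_{k+1}(G'_{k+1})\\
+\frac{d_{2k-1}}{d_{2k}}(1\ot P_{2k}\ot1)\Bigl(t\ot\bigl(b_kB_k(G'_k)-(-1)^kA_k(G_k)\bigr)\Bigr).
\end{multline}
Note that $\cap_1\Psi_1(R)=A_1(G_1)=R$.

\begin{Lem}\label{Lem:recursion}
There are linear maps $J_k$ with real coefficients, independent of $K$, such that every $Z\in M_N(K)$ with $\Tr Z=0$ satisfies
\[
\Lambda y_k(Z)=J_k\bigl(y_{k-1}(Z),y_k(Z),y_{k+1}(Z)\bigr)+\Psi_k\bigl((1+\theta)Z\bigr)\qquad(k\geq1).
\]
\end{Lem}

\begin{proof}
By~\eqref{eq:lambda}, for $k\geq2$ the three central contractions of $T_k(Z)$ are
\[
\cap_{k-1}T_k(Z)=T_{k-1}(\theta Z),\quad \cap_kT_k(Z)=0,\quad \cap_{k+1}T_k(Z)=T_{k-1}(\theta^{-1}Z).
\]
For $j\leq k-2$, the remaining ones are
\[
\cap_jT_k(Z)=\Lambda^{j-1}(T_{k-j-1}(Z)\ot t),\qquad \cap_{2k-j}T_k(Z)=\Lambda^{j-1}(t\ot T_{k-j-1}(Z)).
\]
These last tensors are killed by any Jones--Wenzl projection which covers both legs of $t$.

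Put $\gamma_k=(d_k\theta+d_{k-2}\theta^{-1})/d_{2k-1}$ and $\gamma'_k=(d_{k-2}\theta+d_k\theta^{-1})/d_{2k-1}$. Apply~\eqref{eq:wenzl} and~\eqref{eq:clasp} with $n=2k-1$ to $T_k(Z)$. Only the terms $j=k\pm1$ survive, and we get
\begin{equation}\label{eq:A}
A_k(Z)=y_k(Z)+(-1)^kB_k(\gamma'_kZ).
\end{equation}
Next apply the mirror image of~\eqref{eq:clasp} to $\Lambda y_k(Z)=(1\ot P_{2k}\ot1)T_{k+1}(Z)$:
\begin{align}
\cap_1\Lambda y_k(Z)&=(P_{2k-1}\ot1)\sum_{j=1}^{2k}(-1)^{j-1}\frac{d_{2k-j}}{d_{2k-1}}\cap_jT_{k+1}(Z)\notag\\
&=B_k(Z)-(-1)^kA_k(\gamma_kZ).\label{eq:B}
\end{align}
Here only $j=1,k,k+2$ contribute. For $k=1$ the two identities read $Z=P_2Z$ and $\cap_1\Lambda Z=\theta Z$, so they hold in that case too.

With $R=(1+\theta)Z$ we have $\gamma_kZ=G_k-b_kZ$ and $\gamma'_kZ=G'_k-b_kZ$. Thus~\eqref{eq:A} and~\eqref{eq:B} give
\begin{align*}
A_{k+1}(Z)&=\bigl[y_{k+1}(Z)+(-1)^kb_{k+1}B_{k+1}(Z)\bigr]+(-1)^{k+1}B_{k+1}(G'_{k+1}),\\
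\cap_1\Lambda y_k(Z)&=\bigl[(1-b_k^2)B_k(Z)+(-1)^kb_ky_k(Z)\bigr]+b_kB_k(G'_k)-(-1)^kA_k(G_k).
\end{align*}
By the mirror image of~\eqref{eq:wenzl},
\[
\Lambda y_k(Z)=A_{k+1}(Z)+\frac{d_{2k-1}}{d_{2k}}(1\ot P_{2k}\ot1)\bigl(t\ot\cap_1\Lambda y_k(Z)\bigr).
\]
The terms in square brackets define $J_k$, and the others add up to $\Psi_k(R)$.
\end{proof}

\subsection{The weakly regular cocycle}

Let $\Fm$ be the free left $\Pol$-module on symbols $f_{ab}$, $1\leq a,b\leq N$, with the inner product $\langle xf_{ab},x'f_{a'b'}\rangle=\varphi(x^*x')\delta_{aa'}\delta_{bb'}$. The following is a version of the cocycle of~\cite{FV}, with the quantitative information that we need.

\begin{Lem}\label{Lem:cocycle}
There is a matrix $c$ with entries in a Hilbert space ultrapower of $\Fm$ such that $\theta c=-c$, $\Tr c=0$, $\sum_i\langle c_{ij},c_{ij'}\rangle=\delta_{jj'}$, and
\[
\langle y_k(c)_{\mathbf m},y_l(c)_{\mathbf n}\rangle=\delta_{kl}\,\nu_k^2\,(P_{2k})_{\mathbf{mn}},\qquad\text{with }\nu_k^2\asymp q^k .
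\]
\end{Lem}

\begin{proof}
The operator $\theta$ is unitary on the completion of $M_N(\Fm)$. Put $f=[f_{ab}]$. For $p\geq1$, with the subscripts of $m$ read modulo $p$,
\[
\langle f,\theta^pf\rangle=\sum_{m_0,\dots,m_{p-1}}\varphi(u_{m_{p-1}m_{p+1}}\cdots u_{m_1m_3}u_{m_0m_2}).
\]
This is the number of noncrossing pairings of $p$ points on a circle which are invariant under rotation by two steps. Any noncrossing pairing joins two neighbours, so an invariant one joins only neighbours. The number is therefore $0$ for odd $p$, $1$ for $p=2$, and $2$ for even $p\geq4$. As $\|f\|^2=N^2$, the spectral measure of $f$ is
\[
\delta_1+\delta_{-1}+(N^2-2-2\cos2\vartheta)\,\frac{d\vartheta}{2\pi}.
\]
We can thus choose continuous functions $\psi_n$ on the circle, vanishing at $\pm1$ and with supports shrinking to $-1$, such that $\|\psi_n(\theta)f\|^2=N$. These vectors are orthogonal to $\ker(\theta^2-1)$, which contains every $z1$, so they are traceless. Approximate $\psi_n$ within $1/n$ by Laurent polynomials $p_n$, and let $c$ be the class of $(p_n(\theta)f)_n$. Then $\theta c=-c$, $\Tr c=0$ and $\|c\|^2=N$.

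The Gram matrix between the entries of $T_k(f)$ and $T_l(f)$ is a combination of Temperley--Lieb diagrams. Indeed, the Haar trace pairs the row indices of the $u$'s among themselves without crossings, and likewise the column indices, while the indices of $f$ give two through strings between these two groups. Each $y_k(p_n(\theta)f)$ is a combination of images of the $T_l(f)$ under diagrams. The Gram matrix of $y_k(c)$ and $y_l(c)$ is therefore an intertwiner between $H_{2k}$ and $H_{2l}$, so it has the stated form.

It remains to estimate $n_k=\|y_k(c)\|^2=\nu_k^2d_{2k}$. We have $n_1=N$, which gives the normalization of $c$. Let $k\geq2$. By the partial trace formula and the unitarity of $U$,
\[
\|A_k(c)\|^2=\|B_k(c)\|^2=\frac{d_{2k-1}}{d_{2k-2}}\,n_{k-1}.
\]
By~\eqref{eq:A}, $A_k(c)$ is the orthogonal sum of $y_k(c)$ and $\pm b_kB_k(c)$. Hence
\[
n_k=(1-b_k^2)\frac{d_{2k-1}}{d_{2k-2}}\,n_{k-1}.
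\]
The factor is strictly positive, and equals $q^{-1}(1+O(q^{2k}))$. So $n_k\asymp q^{-k}$.
\end{proof}

Let $\Hsp_k$ be the span of the entries of $y_k(c)$, and let $\Hsp=\bigoplus_{k\geq1}\Hsp_k$. By Lemma~\ref{Lem:recursion}, $u_{ij}$ maps $\Hsp_k$ into $\Hsp_{k-1}\oplus\Hsp_k\oplus\Hsp_{k+1}$, and this action is given by $J_k$.

Write $\bar{\mathbf m}$ for the reversal of a multi-index, and define an antiunitary $\mathsf j$ on $\Hsp$ by $\mathsf j\,y_k(c)_{\mathbf m}=y_k(c)_{\bar{\mathbf m}}$. For the module structure in which $u_{ij}$ acts as $u_{ji}$, the matrix $c^t$ is again a traceless $(-1)$-eigenvector of $\theta$, and its tensors $y_k$ are the reversals of those of $c$. Since the $J_k$ are real, it follows that $\mathsf j u_{ij}=u_{ji}\mathsf j$. The bilinear form $(x,x')=\langle\mathsf jx,x'\rangle$ therefore satisfies
\begin{equation}\label{eq:bilinear}
(u_{ij}x,x')=(x,u_{ji}x').
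\end{equation}

\subsection{Perturbing the cocycle}

For a module $K$ and $R\in M_N(K)$, define $\Psi^{(k)}\in M_N(\Hsp_k\ot K)$ by
\[
\Psi^{(k)}_{lj}=\nu_k^{-2}\sum_{\mathbf m}y_k(c)_{\bar{\mathbf m}}\ot\Psi_k(R)_{l\mathbf mj},
\]
and let $\Psi=\sum_k\Psi^{(k)}$ as a formal series. On matrices of such series we use the operations
\[
(Ua)_{ij}=\sum_l(u_{il}\ot1)a_{lj},\qquad \Tt(a)_{mk}=\sum_n(1\ot u_{mn})a_{kn}.
\]

\begin{Lem}\label{Lem:formal}
If $R\in(1+\theta)M_N(K)$, then $\Tt(U\Psi)=-\Psi$.
\end{Lem}

\begin{proof}
Write $R=(1+\theta)Z$. We first arrange that $\Tr Z=0$. The element $\chi-N$ is invertible in $M$, so it is not a zero divisor in $\Pol$. Hence $K$ embeds into $(K\oplus\Pol)/\Pol\cdot(\Tr Z,N-\chi)$. This module contains an element $z$ with $(\chi-N)z=\Tr Z$. We replace $K$ by it, and $Z$ by $Z-Uz+z1$. This does not change $R$.

Let $\Phi$ be the linear map $y_k(c)_{\mathbf m}\mapsto y_k(Z)_{\mathbf m}$. Under the bilinear form it corresponds to the formal series $w=\sum_k\nu_k^{-2}\sum_{\mathbf m}y_k(c)_{\bar{\mathbf m}}\ot y_k(Z)_{\mathbf m}$. By Lemma~\ref{Lem:recursion}, $u_{lj}\Phi-\Phi u_{lj}$ sends $y_k(c)_{\mathbf m}$ to $\Psi_k(R)_{l\mathbf mj}$. By~\eqref{eq:bilinear}, this means that
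\[
\Psi_{lj}=(1\ot u_{lj})w-(u_{jl}\ot1)w .
\]
Thus $(U\Psi)_{kn}=\sum_l(u_{kl}\ot u_{ln})w-\delta_{kn}w$. Using $\sum_nu_{mn}u_{ln}=\delta_{ml}$, we obtain
\[
\Tt(U\Psi)_{mk}=(u_{km}\ot1)w-(1\ot u_{mk})w=-\Psi_{mk}.\qedhere
\]
\end{proof}

When $A\subset B(\mathcal K)$, we regard $a\in M_N(\Fm\ot A)$ as an operator from $H\ot\mathcal K$ to the completion of $H\ot\Fm\ot\mathcal K$, so that $a^*a\in M_N(A)$. The same applies with $\Hsp$ in place of $\Fm$. Transposition changes this norm by a factor depending only on $N$. For a real matrix $X$ we put
\[
\Tt_X(a)=X(aX)^t .
\]

\begin{Prop}\label{Prop:ideal}
Let $X\in M_N(A)$ be real and equivariant, and suppose that $R=XX^*-1$ has norm at most $r\leq r_0$. Put $\lambda=r^{-1/10}$. There is an $a\in M_N(\Fm\ot B)$, with entries in the algebraic tensor product, such that
\[
\|a^*a-1+2\lambda R\|\leq Cr,\qquad \|a+U\Tt_X(a)\|\leq Cr,\qquad \|\Tr a\|\leq Cr^{1/2}.
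\]
\end{Prop}

\begin{proof}
It is enough to find $a$ with entries in $\Hsp\ot B$, involving finitely many $\Hsp_k$. Indeed, the three norms then depend continuously on finitely many inner products in the ultrapower of $\Fm$, so we may pass to representatives.

Put $(\Lambda S)_{i\mathbf mj}=\sum_lX_{il}S_{\mathbf m}X_{jl}$. This need not come from a module structure. Still, reading $\theta^{-1}$ as $\cap_3\Lambda$, formula~\eqref{eq:Psi} defines $\Psi^{(k)}=\Psi^{(k)}(X,R)\in M_N(\Hsp_k\ot B)$.

Give tensors the norm $\|S\|^2=\|\sum_{\mathbf m}S_{\mathbf m}^*S_{\mathbf m}\|$. If the last $k$ legs of $T_k(Z)$ are read, in reverse order, as column indices, we obtain the matrix
\[
X_1\cdots X_{k-1}Z_kX_{k-1}^*\cdots X_1^*,
\]
where subscripts indicate legs of $H^{\ot k}$. In $A_k(Z)$ the column indices are restricted to a subspace of dimension $Nd_{k-1}$. In $y_{k-1}(Z)$ they are restricted to one of dimension $d_{k-1}$. Hence, for $k\leq1/r$,
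\[
\|A_k(Z)\|,\ \|B_k(Z)\|\leq Cq^{-k/2}\|Z\| .
\]
Moreover $\|G_k\|,\|G'_k\|\leq Cq^kr$, and $\nu_k^{-1}\leq Cq^{-k/2}$. The powers of $q$ cancel, so that
\begin{equation}\label{eq:level}
\|\Psi^{(k)}\|\leq Cr\qquad(k+1\leq1/r).
\end{equation}

Take $X^\circ$ from Lemma~\ref{Lem:fell}. Since it is a real unitary, the formula $u_{ij}\cdot b=\sum_lX^\circ_{il}bX^\circ_{jl}$ does make $B(\mathcal K)$ into an $\Pol$-module. For this module $\theta^{-1}Z=X^\circ(ZX^\circ)^t$ and $\Tt=\Tt_{X^\circ}$. The matrix $Y=X-X^\circ$ is real, so $\theta(X^\circ Y^*)=YX^{\circ*}$. Therefore
\[
R^\circ:=(1+\theta)(X^\circ Y^*)=R-YY^*=R+O(r^2),
\]
and Lemma~\ref{Lem:formal} applies to $\Psi^\circ=\Psi(X^\circ,R^\circ)$. The expression $\Psi^{(k)}(X,R)$ is a sum of terms which are linear in $R$ and multilinear in at most $2k+2$ copies of $X$. The estimate above remains valid when the copies are different real matrices. Replacing them one at a time gives
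\begin{equation}\label{eq:compare}
\|\Psi^{(k)}-\Psi^{\circ(k)}\|\leq Ckr^2\qquad(k+1\leq1/r).
\end{equation}

Let $L=\lceil\lambda^2\rceil$, and let $g$ act on $\Hsp_k$ as the scalar $\max(0,1-(k-1)/L)$. Put $a_1=gU\Psi$ and $a_1^\circ=gU\Psi^\circ$. Only the terms with $k\leq L+1$ contribute. As the $\Hsp_k$ are orthogonal, \eqref{eq:level} and~\eqref{eq:compare} give
\[
\|a_1\|\leq CL^{1/2}r,\qquad \|a_1-a_1^\circ\|\leq CL^{3/2}r^2 .
\]
The operator $g$ commutes with $\Tt_{X^\circ}$. By Lemma~\ref{Lem:formal},
\[
a_1^\circ+U\Tt_{X^\circ}(a_1^\circ)=(gU-Ug)\Psi^\circ .
\]
Since $U$ is tridiagonal, $\|gU-Ug\|\leq2/L$, and this commutator vanishes on $\Hsp_k$ for $k>L+1$. Thus
\[
\|a_1+U\Tt_X(a_1)\|\leq CL^{-1/2}r+CL^{3/2}r^2\leq Cr/\lambda .
\]
Finally, $gc=c$ and $\theta c=-c$ give
\[
(c^*a_1)_{ij}=-\sum_l\langle c_{il},\Psi^{(1)}_{lj}\rangle=-(\cap_1\Psi_1(R))_{ij}=-R_{ij}.
\]

Put $a=c+\lambda a_1$. Then $a^*a=1-2\lambda R+O(\lambda^4r^2)$, and $\lambda^4r^2\leq r$. We have $\Tt_X(c)=XX^*c^t$ and $Uc^t=-c$, so $c+U\Tt_X(c)=O(r)$. This proves the second estimate. The third follows from $\Tr c=0$ and $\|\lambda a_1\|\leq C\lambda^2r$.
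\end{proof}

\section{Stability of the orthogonality relations}

\begin{Theorem}\label{Thm:stability}
There are $r_1,C>0$, depending only on $N$, with the following property. Let $\Op_N$ act on $(A,\tau)$ preserving the trace. Let $X\in M_N(A)$ be real and equivariant, with $\|XX^*-1\|\leq r\leq r_1$. Then there is a real equivariant unitary $X'\in M_N(A*L(\F_\infty))$ such that
\[
\|X'-X\|\leq Cr^{1/20}.
\]
In particular, $u_{ij}\mapsto X'_{ij}$ defines a trace-preserving embedding of $M$.
\end{Theorem}

The proof has three steps. We construct the increments, estimate their sums in operator norm, and iterate.

\begin{Prop}\label{Prop:noise}
Let $X,R,r,\lambda$ be as in Proposition~\ref{Prop:ideal}. After adjoining $N^2$ free circular elements to $A$, there are a real equivariant matrix $\xi$, linear over $A$, and a symmetric $\kappa\in M_N(\R)$ with $\|\kappa\|\leq C$, such that
\begin{enumerate}
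\item $\tn{\xi X^*}\leq C$ and $\tn{\xi X^*+X\xi^*}\leq Cr$,
\item $\|E(\xi\xi^*)-\kappa+2\lambda R\|\leq Cr$,
\item $\|\xi\|_2\geq1$ and $\|\sum_{i,j}[\xi_{ij},X_{ij}]\|\leq Cr^{1/2}$.
\end{enumerate}
\end{Prop}

\begin{proof}
Let $s_{ab}$ be the circular elements, of variance $1$, and take $V_n,W_n$ from Lemma~\ref{Lem:radial}. Define a linear map $v\colon\Fm\to B'$ by
\[
v(u^{(n)}_{\mu\nu}f_{ab})=\sum_\gamma (V_n)_{\mu\gamma}\,s_{ab}\,((V_n)_{\nu\gamma})^* .
\]
By~\eqref{eq:schur} and the unitarity of $V_n$, for $x,x'\in\Fm$ and $y\in B$ we have
\begin{equation}\label{eq:free}
E(v(x)^*yv(x'))=\tau(y)\langle x,x'\rangle=E(v(x')yv(x)^*).
\end{equation}
Extend $v$ to $\Fm\ot A$ by $v(x\ot b)=v(x)b$, and apply it to matrices entrywise. For $a\in M_N(\Fm\ot B)$, \eqref{eq:free} gives $E(v(a)^*v(a))=a^*a$ and $\tn{v(a)}\leq\sqrt N\|a\|$.

We claim that $v$ is almost a module map. For a column $\eta\in H\ot\Fm\ot A$, put $\mathcal C(\eta)=Xv(\eta)-v(UX\eta)$. The claim is that
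\begin{equation}\label{eq:claim}
E(\mathcal C(\eta)^*y\,\mathcal C(\eta))\leq Cr^2\tau(y)\,\eta^*\eta\qquad(0\leq y\in M_N(B)).
\end{equation}
Different circular elements contribute orthogonally, so we consider a single one, $s$, with corresponding symbol $f$. Write $\eta_j=\sum u^{(n)}_{\mu\nu}f\ot\eta^{n\mu}_{j\nu}$. We regard $\eta^{n\mu}$ as a column in $H\ot H_n\ot A$, so that $\eta^*\eta=\sum_{n,\mu}d_n^{-1}\eta^{n\mu*}\eta^{n\mu}$. For matrices $Z_n\in B(H\ot H_n)\ot A$, equivariant for $U\ot U^{(n)}$, and columns $z^{n\mu}\in H\ot H_n\ot A$, put
\[
\Xi(Z,z)_i=\sum_{n,\mu,\gamma}(Z_n)_{i\mu,\gamma}\,s\,z^{n\mu}_\gamma .
\]
The definitions give
\[
Xv(\eta)=\Xi\bigl(X\ot V_n,\,(1\ot V_n^*)\eta^{n\mu}\bigr),\qquad v(UX\eta)=\Xi\bigl(W_n,\,W_n^*(X\ot1)\eta^{n\mu}\bigr).
\]
By Lemma~\ref{Lem:radial}, both $X\ot V_n-W_n$ and $1\ot V_n^*-W_n^*(X\ot1)$ are $O(r)$, uniformly in $n$. So~\eqref{eq:claim} follows from
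\begin{equation}\label{eq:Xi}
E(\Xi^*y\,\Xi)\leq C\tau(y)\sup_n\|Z_n\|^2\sum_{n,\mu}d_n^{-1}z^{n\mu*}z^{n\mu}.
\end{equation}
To prove~\eqref{eq:Xi}, split $\Xi$ into two parts, according to whether $\gamma$ runs over a basis of $H_{n+1}$ or of $H_{n-1}$. For each part, the left side is the quadratic form in the $z^{n\mu}_\gamma$ given by the scalar matrix
\[
\sum_{i,i'}\tau\bigl(((Z_n)_{i\mu,\gamma})^*\,y_{ii'}\,(Z_{n'})_{i'\mu',\gamma'}\bigr).
\]
By~\eqref{eq:schur}, this matrix is diagonal in $n$ and $\gamma$. On a unit vector in the index $\mu$ it takes the value $Nd_{n\pm1}^{-1}\tau(y\tilde Z\tilde Z^*)$, where $\tilde Z$ is a compression of $Z_n$ with $N$ rows. This is at most $Cd_n^{-1}\tau(y)\|Z_n\|^2$, which proves~\eqref{eq:Xi} and the claim.

Now take $a$ from Proposition~\ref{Prop:ideal}, and put
\[
\zeta=v(a)X,\qquad \xi=\zeta+\overline\zeta,\qquad D=\zeta X^*+X\zeta^t .
\]
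Then $\xi$ is real and equivariant. Applying $\mathcal C$ to each column, we have
\[
D=v\bigl(aR+a+U\Tt_X(a)\bigr)+\mathcal C\bigl((aX)^t\bigr),
\]
so $\tn D\leq Cr$. Assertion 1 follows from the identities
\begin{equation}\label{eq:xi}
\xi X^*+X\xi^*=D+D^*,\qquad \xi X^*=\zeta X^*-(\zeta X^*)^*+D^* .
\end{equation}

By circularity, $E(\xi\xi^*)=E(\zeta\zeta^*)+E(\overline\zeta\,\overline\zeta^{\,*})$. The first term is a scalar matrix by~\eqref{eq:free}. For the second, $\overline\zeta^{\,*}=\zeta^t=X^{-1}(D-\zeta X^*)=-X^{-1}v(a)+O(r)$. Hence
\[
E(\overline\zeta\,\overline\zeta^{\,*})=a^*a+O(r)=1-2\lambda R+O(r).
\]
So $E(\xi\xi^*)+2\lambda R$ is within $Cr$ of a scalar matrix, and therefore within $Cr$ of its entrywise trace $\kappa$. This matrix $\kappa$ is real and symmetric because $\xi$ and $X$ are real. This proves assertion 2.

Finally, $\|\xi\|_2^2=2\|\overline\zeta\|_2^2=2+O(\lambda r)$. Also $\sum_{i,j}[\xi_{ij},X_{ij}]=\Tr(\xi X^*)-\Tr(\xi X^*)^*$. By~\eqref{eq:xi} and $\zeta X^*=v(a)+O(r)$, its norm is at most $C\|\Tr a\|+Cr$.
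\end{proof}

The next lemma is a variant of the operator norm Burkholder--Gundy inequality of Biane and Speicher~\cite{BS}. We prove it with a barrier argument modelled on~\cite{BSS}.

\begin{Lem}\label{Lem:martingale}
Let $A^0\subset\dots\subset A^m$ be obtained by successively adjoining finite free circular families, with fixed point algebras $B^k$ and expectations $E_k$ onto $A^k$. Let $D_k,F_k\in M_N(B^{k+1})$ be linear over $A^k$, with $\tn{D_k},\tn{F_k}\leq1$. Then
\[
\Bigl\|\sum_{k<m}D_k\Bigr\|\leq C\sqrt m,\qquad \Bigl\|\sum_{k<m}\bigl(D_kF_k-E_k(D_kF_k)\bigr)\Bigr\|\leq C\sqrt m .
\]
\end{Lem}

\begin{proof}
By taking real and imaginary parts and polarizing, it suffices to bound $S_m=\sum_{k<m}\Delta_k$ from above, where either $\Delta_k=D_k=D_k^*$ or $\Delta_k=\pm(F_kF_k^*-E_k(F_kF_k^*))$.

Work on $L^2(M_N(A^{k+1}))$, and let $p$ be the projection onto $L^2(M_N(A^k))$. In both cases $\Delta_k\leq\ell+\ell^*+\ell'\ell'^*$, where $p\ell=p\ell'=0$ and
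\[
\ell^*Z\ell\leq\tau(Z),\qquad \ell'^*Z\ell'\leq\tau(Z)\qquad(0\leq Z\in M_N(B^k)).
\]
In the first case take $\ell=\ell(D_k)$ and $\ell'=0$. In the second take $\ell=\pm\ell(F_k)\ell(F_k^*)$ and $\ell'=\ell(F_k)$.

Put $\rho=1/(2\sqrt m)$ and $x_k=\rho^{-1}+3k\rho$. We show by induction that $x_k-S_k$ is positive and invertible, and that its inverse $Z$ satisfies $\tau(Z)\leq\rho$. This is clear for $k=0$. Assume it for $k$. As $Z$ commutes with $p$,
\[
\ell'\ell'^*\leq\rho Z^{-1}(1-p),\qquad \ell+\ell^*\leq\tfrac12Z^{-1}(1-p)+2\ell^*Z\ell .
\]
Since $\rho\leq1/2$, we obtain $x_{k+1}-S_{k+1}\geq Z^{-1}p+\rho$. Inverting this inequality and evaluating at the trace vector completes the induction. Thus $S_m\leq x_m\leq4\sqrt m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:stability}]
Fix $r\leq r_0$ and $\lambda=r^{-1/10}$. Choose $\eps\leq r$ such that $m=1/(\lambda\eps^2)$ is an integer. Let $X_0$ be real and equivariant with $\|X_0X_0^*-1\|\leq r/2$. As long as $R_k=X_kX_k^*-1$ has norm at most $r$, apply Proposition~\ref{Prop:noise} to $X_k$ with a new circular family, and put
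\begin{equation}\label{eq:step}
X_{k+1}=(1-\tfrac12\eps^2\kappa_k)X_k+\eps\xi_k .
\end{equation}
This matrix is again real and equivariant. With $\omega=1-2\lambda\eps^2$, assertion 2 gives
\[
R_{k+1}=\omega R_k+\eps(\xi_kX_k^*+X_k\xi_k^*)+\eps^2\bigl(\xi_k\xi_k^*-E_k(\xi_k\xi_k^*)\bigr)+O(\eps^2r).
\]
Note that $\xi_k\xi_k^*=(\xi_kX_k^*)\cdot(X_kX_k^*)^{-1}(\xi_kX_k^*)^*$. We solve the recursion and apply Lemma~\ref{Lem:martingale}, absorbing the powers of $\omega$ into its terms. For $k\leq m$ this yields
\[
\|R_k\|\leq\omega^k\frac r2+C\bigl(\eps\sqrt m\,r+\eps^2\sqrt m+m\eps^2r\bigr)\leq\omega^k\frac r2+C\lambda^{-1/2}r .
\]
For small $r_0$ the last term is at most $r/8$. So the construction continues up to $k=m$. As $\omega^m\leq e^{-2}$, we get $\|R_m\|\leq r/4$.

Next, $\xi_kX_0^*=(\xi_kX_k^*)(X_kX_k^*)^{-1}X_kX_0^*$ satisfies $\tn{\xi_kX_0^*}\leq C$. Lemma~\ref{Lem:martingale} therefore gives
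\begin{equation}\label{eq:displacement}
\Bigl\|\sum_{j<k}\eps\xi_j\Bigr\|\leq C\eps\sqrt k,\qquad \Bigl\|X_k-X_0-\sum_{j<k}\eps\xi_j\Bigr\|\leq Ck\eps^2 .
\end{equation}
In particular, $\|X_m-X_0\|\leq C\lambda^{-1/2}=Cr^{1/20}$. We call the passage from $X_0$ to $X_m$ a \emph{round at level $r$}.

Now let $X$ and $r$ be as in the theorem, with $r_1=r_0/2$. Perform successive rounds at the levels $2r,r,r/2,\dots$. The errors tend to zero, and the displacements have sum at most $Cr^{1/20}$. The matrices thus converge in norm to a real equivariant unitary $X'$. The circular elements that were adjoined generate $L(\F_\infty)$.
\end{proof}

\section{Entropy and fundamental group}

We first use the same process to deform the exact solution $U$. The last estimate below says that the deformation is almost orthogonal to the unitary orbit of $U$.

\begin{Prop}\label{Prop:deformation}
For every $0<\delta<1$ there is a real matrix $Q$ over $M*L(\F_\infty)$ such that the entries of $U+Q$ have the same joint distribution as those of $U$, and
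\[
\|Q\|\leq C\delta,\quad \|Q\|_2\geq\delta-C\delta^2,\quad \|E_M(Q)\|_2\leq C\delta^2,\quad \Bigl\|\sum_{i,j}[Q_{ij},u_{ij}]\Bigr\|_2\leq C\delta^2 .
\]
\end{Prop}

\begin{proof}
Let $\Op_N$ act on $A=M$ by the coproduct. Choose $r\leq r_1$ such that $r^{1/20}\leq\delta^2$ and $\lambda\delta^2$ is an integer. Starting from $X_0=U$, perform $\lambda\delta^2$ rounds, all at level $r$. This makes $\delta^2/\eps^2$ steps of the form~\eqref{eq:step}, and the proof of~\eqref{eq:displacement} applies to the whole sequence. Then use Theorem~\ref{Thm:stability} to move the last matrix, by at most $C\delta^2$, to a real equivariant unitary $U+Q$. We obtain
\[
Q=\sum_k\eps\xi_k+O(\delta^2),\qquad \|Q\|\leq C\delta,\qquad \|X_k-U\|\leq C\delta .
\]
The $\xi_k$ are martingale differences with $\|\xi_k\|_2\geq1$, which gives the second and third estimates. The elements $\sum_{i,j}[(\xi_k)_{ij},u_{ij}]$ are also martingale differences. By assertion 3 of Proposition~\ref{Prop:noise}, their norms are at most $C(\delta+r^{1/2})\leq C\delta$. Their orthogonality gives the last estimate.
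\end{proof}

\begin{Theorem}\label{Thm:main}
For every $N\geq3$ we have $0<h(L(\FO_N))<\infty$. The factors $L(\FO_N)^t$, $t>0$, are mutually nonisomorphic. In other words, the fundamental group of $L(\FO_N)$ is trivial.
\end{Theorem}

\begin{proof}
By (a) and (c) of Section~\ref{sec:entropy}, we only have to prove that $h(M)>0$. Fix a small $\delta$, depending only on $N$, and take $Q$ from Proposition~\ref{Prop:deformation}. The constants $C$ below do not depend on $\delta$.

\emph{A random model.} By (b), there are real matrices $U_n$ over $M_n(\C)$, with contractive entries, converging in distribution to $U$. Write $L(\F_\infty)=W^*(S_1,S_2,\dots)$ with free standard semicircular $S_i$. Choose a real matrix $p$ of polynomials in the $u_{ij}$ and finitely many $S_i$, with $\|p-Q\|_2<\delta^2$.

Evaluate $p$ at $U_n$ and at independent GUE matrices whose spectra have been truncated to $[-2,2]$. Then truncate the spectrum of each entry to $[-\|Q\|,\|Q\|]$. Call the resulting random matrix $F_n$. Truncation is $1$-Lipschitz for $\|\cdot\|_2$. So $\|F_n\|\leq C\delta$, and $F_n$ is a Lipschitz function of the GUE matrices, with a constant independent of $n$.

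By asymptotic freeness~\cite{Voi}, $(U_n,F_n)$ converges in distribution, in probability, to a pair $(U,F)$ with $\|F-Q\|_2<\delta^2$. Hence, with probability tending to $1$,
\begin{equation}\label{eq:good}
\|F_n\|_2\geq\delta-C\delta^2,\qquad \Bigl\|\sum_{i,j}[(F_n)_{ij},(U_n)_{ij}]\Bigr\|_2\leq C\delta^2 .
\end{equation}
We can also evaluate a finer approximation of $Q$ at the same random matrices. This shows that for every neighbourhood $\mathcal U$, with probability tending to $1$, the matrix $U_n+F_n$ lies within $2\delta^2$ of $\Gamma_n(\mathcal U)$.

Two independent copies of $F_n$ converge to two copies of $F$ which are free over $M$. Therefore $\|\mathbb EF_n\|_2\to\|E_M(F)\|_2\leq C\delta^2$. If $\delta$ is small, Gaussian concentration gives an $\alpha>0$ such that, for all large $n$ and every possible value $F'$ of $F_n$,
\begin{equation}\label{eq:concentration}
\mathbb P\bigl(\langle F',F_n\rangle\geq\delta^2/2\bigr)\leq e^{-\alpha n^2}.
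\end{equation}
We show that $h(M)\geq\alpha/2$. Suppose that this fails.

\emph{Reduction to one orbit.} For some $\mathcal U$ and all large $n$ we have $K_{\delta^2}(\Gamma_n(\mathcal U))\leq e^{\alpha n^2/2}$. So there are a matrix $Y_n$ and an event of probability at least $\frac12e^{-\alpha n^2/2}$ on which~\eqref{eq:good} holds and
\begin{equation}\label{eq:orbit}
\|U_n+F_n-wY_nw^*\|_2\leq3\delta^2\qquad\text{for some }w\in\mathrm U(n).
\end{equation}
After conjugating $Y_n$, we may assume that $\|Y_n-U_n\|_2\leq C\delta$. Every $w$ in~\eqref{eq:orbit} then satisfies $\|[w,U_n]\|_2\leq C\delta$.

\emph{Reduction to small conjugations.} Consider the positive operator $x\mapsto\sum_{i,j}[(U_n)_{ij},[(U_n)_{ij},x]]$ on $M_n(\C)$. Its eigenvalue distribution converges to the distribution of
\[
2N-2\sum_{i,j}u_{ij}\ot u_{ij}^{\mathrm{op}}\in M\bar\ot M^{\mathrm{op}} .
\]
Identifying $M^{\mathrm{op}}$ with $M$ by the antipode, this element becomes $2N-2\Delta(\chi)\geq2N-4\geq2$. So the spectral subspace for $[0,1]$ has dimension $o(n^2)$, and its unit ball has a $\delta$-net with $e^{o(n^2)}$ points. Each $w$ in~\eqref{eq:orbit} lies within $C\delta$ of this net.

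There is consequently an event $\Omega_n$, of probability at least $e^{-\alpha n^2/2-o(n^2)}$, on which~\eqref{eq:good} and~\eqref{eq:orbit} hold with $w$ in a fixed $\|\cdot\|_2$-ball of radius $C\delta$.

\emph{Conclusion.} Let $F',F''$ be two values of $F_n$ on $\Omega_n$, with unitaries $w',w''$, and put $z=w''w'^*$. Then
\[
\|z-1\|_2\leq C\delta,\qquad \|z(U_n+F')-(U_n+F'')z\|_2\leq6\delta^2 .
\]
As $\|F'\|,\|F''\|\leq C\delta$, it follows that
\[
\|F''-F'-[z-1,U_n]\|_2\leq C\delta^2 .
\]
By the trace property and~\eqref{eq:good}, $|\langle[z-1,U_n],F''\rangle|\leq C\delta^3$. Taking the inner product with $F''$, we get
\[
\langle F',F''\rangle\geq\|F''\|_2^2-C\delta^3\geq\delta^2/2
\]
for small $\delta$. Keeping $F'$ fixed and letting $F''$ vary, \eqref{eq:concentration} gives $\mathbb P(\Omega_n)\leq e^{-\alpha n^2}$. For large $n$ this is a contradiction.
\end{proof}

\section{Complements on other quantum groups}

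For a finite-dimensional C$^*$-algebra $D$, let $\Aut^+(D)$ be its quantum automorphism group with respect to the Plancherel trace.

\begin{Cor}
Each of the following II$_1$ factors has finite, strictly positive $1$-bounded entropy and trivial fundamental group.
\begin{enumerate}
\item $L(\FO_F)$, for a unitary matrix $F$ of size $N\geq3$ with $F\overline F=\pm I_N$.
\item $L^\infty(\Aut^+(D))$, when $\dim D=N^2$ with $N\geq3$. In particular, this covers $L^\infty(S^+_{N^2})$.
\end{enumerate}
\end{Cor}

\begin{proof}
These algebras are factors by~\cite{VV,Bra2}. Let $P_0\subset P$ be an inclusion of II$_1$ factors of finite index $t$. The quasi-normalizer of $P_0$ is all of $P$, so $h(P)\leq h(P_0)$ by \cite[Proposition~3.2 and Theorem~3.8]{Hay}. Applying this to the basic construction $P\subset P_0^{\,t}$ gives $t^{-2}h(P_0)\leq h(P)$. Hence the condition $0<h<\infty$ passes between $P_0$ and $P$ in both directions.

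Every factor in the first family, including $L(\FO_N)$, contains $L^\infty(\Aut^+(M_N))$ with index two, as the algebra generated by its even representations. Every factor in the second family, including $L^\infty(\Aut^+(M_N))$, embeds with finite index in a matrix algebra over $L^\infty(S_{N^2}^+)$ by \cite[Theorem~A]{BEHY}. The assertion now follows from Theorem~\ref{Thm:main} and (c).
\end{proof}

\end{document}
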